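\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}

\title[Infinite polygons with three points on a line]{Infinite Generalized Polygons\\with Three Points on a Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every sufficiently large even~$n$ we construct an infinite
generalized $n$-gon with exactly three points on each line.  Every larger
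finite line size occurs as well.  This answers Tits's question on
semi-finite polygons for the smallest possible lines.  Together with the
Feit--Higman theorem, it determines for large~$n$ all orders $(s,t)$ of
thick generalized $n$-gons with $s$ finite.

The construction is a free completion in which the opposition relation is
fixed before the paths that realize it exist.  For lines of size three,
extending this relation is a tiling problem with parity obstructions of
unbounded range.  We confine these obstructions to two forests and show
that the condition which does so can be passed from each stage of the
completion to the next.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection*{From the Hall--Janko near octagon to a question of Tits}

A near $2d$-gon is a point--line geometry of diameter~$d$ in which each
line has a unique point nearest to any given point \cite{ShultYanushka}.
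Several exceptional objects occur among those with three points on a line.
Cohen and Tits determined the finite generalized hexagons of this kind and
characterized the $315$-point near octagon of the Hall--Janko group by its
parameters \cite{CohenTits}.  H\"ohn recovered that near octagon from the
icosian Leech lattice and proved that its realization by quaternionic
lines is rigid \cite{Hoehn}.

The sum of the two Galois-conjugate Gram matrices in \cite[\S5.2]{Hoehn}
is a multiple of the kernel
\begin{equation}\label{eq:kernel}
 (u,v)\longmapsto\left(-\tfrac12\right)^{\rho(u,v)},
\end{equation}
where $\rho$ is the distance in the collinearity graph.  This kernel is
positive semidefinite on every finite regular near polygon with three
points on a line; compare \cite[\S6.4]{BCN}.  For a generalized polygon
its positivity bounds the number of lines through a point in terms of~$d$
(Proposition~\ref{prop:euclidean}).  One would like to know whether such
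a bound already follows from the incidence axioms.

This is the first case of a question of Tits.  A generalized $n$-gon is a
geometry whose incidence graph has diameter~$n$ and girth~$2n$.  It has
order $(s,t)$ if each line has $s+1$ points and each point is on $t+1$
lines, and it is thick if $s,t\ge2$.  Tits asked whether a thick polygon
can be \emph{semi-finite}, with $s$ finite and $t$ infinite.  The question
is Problem~5 in Van Maldeghem's list \cite[Appendix~E]{VM}; see also
\cite{Thas}.

The published results point toward finiteness.  There is no semi-finite
quadrangle with $s=2$ by Cameron \cite{Cameron}, with $s=3$ by Brouwer and
Kantor \cite{Brouwer}, or with $s=4$ by Cherlin \cite{Cherlin}.  De Bruyn
excluded semi-finite near polygons with $s=2$ in which any two points at
distance two lie in a quad \cite{DeBruynFinite}.  Bishnoi and De Bruyn
excluded semi-finite hexagons with $s\le4$ that contain a known hexagon of
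order $(s,s)$ \cite{BDB1,BDB2}.  We know of no published example for any
$n$ and~$s$.

\subsection*{Polygons with finite lines}

Our main result is that three points on a line do not force finiteness.

\begin{theorem}[three points on a line]\label{thm:three}
For every even $n\ge2\cdot10^7$ there is a generalized $n$-gon with three
points on each line and infinitely many lines through each point.
\end{theorem}

Larger lines are easier to treat, and for large~$n$ we obtain a complete
answer.

\begin{theorem}[orders with finite lines]\label{thm:orders}
Let $s\ge2$ be an integer and $t\ge2$ a cardinal.  Assume
$n\ge2\cdot10^7$ if $s=2$, and $n\ge200$ if $s\ge3$.  A generalized
$n$-gon of order $(s,t)$ exists if and only if $n$ is even and $t$ is
infinite.
\end{theorem}

Both theorems are proved in Section~\ref{sec:consequences}.

\subsection*{Prescribing opposition in a free completion}

Tits's free construction \cite{Tits} joins distant elements by new paths
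until the diameter is correct.  It adds points to old lines without bound.
If lines are to stay finite, a point that is too far from a line must be
joined to one of the existing points of that line, and a careless earlier
choice can make all of these joins illegal.

We therefore decide in advance which point of each line will be nearest to
each point.  When a new path is added, these decisions have to be extended
to all pairs consisting of an old and a new point.  For $s=2$, the
decisions between two paths form an array of zeros and ones with no two
adjacent ones and with a one in every $2\times2$ square.  Next to a long
string of zeros the entries must alternate, so a parity can be transmitted
over any distance.  Some boundary values admit no extension.  We prove that
the extension exists if no previously added path carries a long string of
zeros, and that it can be chosen to preserve this property
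(Theorem~\ref{thm:extension}).

\subsection*{Inputs and contributions}

Apart from elementary facts in \cite[Chapter~1]{VM} and the
L\"owenheim--Skolem theorem, the only external input is the theorem of
Feit and Higman \cite{FeitHigman}: a finite generalized $n$-gon of order
$(s,t)\ne(1,1)$ has $n\in\{2,3,4,6,8,12\}$.

Several ideas are borrowed.  Completion by new paths is due to Tits, and
our finite stages are open partial polygons, as in \cite{AmmerTent}.  The
distance function from a new point is a variant of De Bruyn's polygonal
valuations \cite{DeBruynVal}.  The elementary moves of
Section~\ref{sec:paths} are Kempe changes of $3$-colorings.  Our lists of
admissible values are arc consistent in the sense of \cite{Mackworth}, and
solving a coloring problem along long unbranched paths is a familiar
device for sparse graphs; see \cite{GGH}.  What is added here is the
prescribed opposition relation and the proof that it extends.

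Section~\ref{sec:partial} reduces the construction to a finite extension
problem, and Section~\ref{sec:large} solves it for $s\ge3$.  The rest of
the paper concerns $s=2$.  Section~\ref{sec:paths} treats a single path,
Section~\ref{sec:core} treats the part of the geometry where there is
little freedom, and Section~\ref{sec:completion} combines the two.

\section{Partial polygons and ears}\label{sec:partial}

Throughout, $s\ge2$ and $d\ge100$ are integers, and $D=d-1$.  Intervals
are intervals of integers.  A \emph{geometry} is a connected partial linear
space with $s+1$ points on each line.  A \emph{path} of length~$\ell$ is a
sequence $e_0,M_1,e_1,\dots,M_\ell,e_\ell$ of distinct points and distinct
lines, each incident with the next.  The $e_j$ are its \emph{vertices},
and the other points of its lines are its \emph{side points}.  Cycles are
defined similarly.

\subsection{Closeness and the extended distance}

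\begin{definition}\label{def:partial}
A \emph{partial $2d$-gon} is a finite geometry $\Gamma$ with a symmetric
relation on its points, called \emph{closeness}, such that
\begin{enumerate}[label=(P\arabic*)]
\item there is no cycle of length less than $2d$;
\item points at distance at most $D$ are close;
\item if $\rho(u,M)\ge D$ for a point $u$ and a line $M$, then exactly one
point of $M$ is close to~$u$.
\end{enumerate}
Points that are not close are \emph{opposite}.  A close pair at distance
greater than $D$ is \emph{pending}.  Put $\delta(u,v)=\min\{\rho(u,v),D\}$
for close points and $\delta(u,v)=d$ for opposite points.
\end{definition}

\begin{lemma}[the extended distance]\label{lem:distance}
Let $u$ be a point of a partial $2d$-gon.
\begin{enumerate}[label=(\alph*)]
\item On each line, $\delta(u,\cdot)$ has a unique minimum, at the
\emph{$u$-nearest point}, and all other values are one greater.
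\item A point $w$ close to $u$ is the $u$-nearest point of all lines
through $w$ with at most one exception.  If $1\le\rho(u,w)\le D$, there is
an exception, called the \emph{$u$-line} of~$w$.
\item Pending pairs have distance at least $d+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (P1) if $\rho(u,M)<D$, and from (P3) otherwise.  Two
exceptions in (b) would give two paths of length at most $D$ from $u$
to~$w$, contrary to (P1).  If $\rho(u,v)=d$, then $v$ is on a line at
distance $D$ from $u$, and (P2) and (P3) show that $v$ is opposite~$u$.
\end{proof}

We often use (b) in the following form.  Along a path of points close
to~$u$, the function $\delta(u,\cdot)$ first decreases strictly, is then
constant for at most one step, and then increases strictly.  Any of these
three parts may be empty.

To \emph{adjoin an ear} is to join two points by a path of length $D$ whose
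lines, inner vertices and side points are all new.  We say that $\Gamma$ is
\emph{built from ears} if it arises from a path of length $d+1$ by
adjoining ears successively.  In such a geometry,
\begin{equation}\label{eq:cycle}
 \text{every cycle passes through all vertices of some ear.}
\end{equation}
Indeed, take the last ear that contributes a line to the cycle.  When it
was adjoined, its side points were on one line and its inner vertices on
two.

Put $R=10^5$.  A partial $2d$-gon built from ears is \emph{dense} if, for
every point $u$, any $R$ consecutive vertices of any ear include a point
close to~$u$.

\begin{theorem}[extension across an ear]\label{thm:extension}
Let $\Gamma$ be a partial $2d$-gon built from ears, and let $\Gamma'$ be
obtained by adjoining an ear to a pending pair.
\begin{enumerate}[label=(\alph*)]
\item If $s\ge3$, closeness extends so that $\Gamma'$ is a partial
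$2d$-gon.
\item If $s=2$, $d\ge10^7$ and $\Gamma$ is dense, closeness extends so that
$\Gamma'$ is a dense partial $2d$-gon.
\end{enumerate}
\end{theorem}

\subsection{Columns and profiles}

Fix $\Gamma$ and a pending pair $(y,z)$.  Let the new ear have vertices
$y=m_0,m_1,\dots,m_D=z$ and lines
\[
 N_i=\{m_{i-1},m_i\}\cup X_i,\qquad |X_i|=s-1\qquad(1\le i\le D).
\]
Unless stated otherwise, points, lines and ears are now those
of~$\Gamma$.  For a point $w$ put
\[
 f(w)=D-\delta(y,w)\ge-1,\qquad g(w)=\delta(z,w)\le D+1.
\]
For a line $M$, let $y_M$ and $z_M$ be its $y$-nearest and $z$-nearest
points, and put $p=p(M)=f(y_M)$ and $q=q(M)=g(z_M)$.  The other points of
$M$ have $f=p-1$ and $g=q+1$, respectively.  We call $q-p$ the
\emph{width} of~$M$.  Interchanging $y$ and $z$ replaces an index $i$ by
$D-i$ and interchanges the roles of $f$ and~$g$; we refer to this as
\emph{reflection}.

We have $f=g$ at $y$ and at $z$, and
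\begin{equation}\label{eq:gap}
 g(w)-f(w)=\delta(y,w)+\delta(z,w)-D\ge2\qquad(w\ne y,z).
\end{equation}
If both distances are less than $D$, this is
Lemma~\ref{lem:distance}(c).  If one of them is $1$, the other is $d$ by
(P3).  In the remaining case one is at least $D$ and the other at
least~$2$.  It follows that lines through $y$ or $z$ have width $0$ and
$y_M=z_M$, that all other lines have positive width, and that
$y_M\ne z_M$ on lines of width~$1$.

Along a path we write $f_j=f(e_j)$ and $g_j=g(e_j)$.

\begin{lemma}[thin paths]\label{lem:thin}
Let $k\le D/3$.  If a path of length at least $2k+2$ satisfies
$f_j<i\le g_j$ for some $i$ and all $j$, then $g_j-f_j>k$ for some~$j$.
\end{lemma}

\begin{proof}
Otherwise $f$ and $g$ both vary by less than $k$.  By \eqref{eq:gap}, one
of $\delta(y,\cdot)$ and $\delta(z,\cdot)$ stays below $(D+k)/2+k\le D$.
By Lemma~\ref{lem:distance}(b), that function varies by at least $k$.
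\end{proof}

\begin{definition}\label{def:profile}
A \emph{column} at $w$ is a set $C\subseteq[f(w),g(w)]$ that contains both
endpoints and no two consecutive integers.  We refer to the integers as
\emph{heights}.  A \emph{profile} at $w$ consists of a column $C_w$ and of
a point $\nu_i(w)\in N_i$ for each $i\in[1,D]$ with $f(w)<i\le g(w)$, where
\[
 \nu_i(w)=m_{i-1}\iff i-1\in C_w,\qquad \nu_i(w)=m_i\iff i\in C_w.
\]
Profiles at the points of a line $M$ are \emph{compatible} if each height
in $[p,q]$ belongs to exactly one of the columns and
$\nu_i\colon M\to N_i$ is bijective for $p<i\le q$.  A \emph{filling} of a
set of lines is a choice of profiles at their points that is compatible on
each of them.
\end{definition}

Given a profile at $w$, declare $w$ \emph{close} to all points of $N_i$ if
$i\le f(w)$ or $i>g(w)$, and otherwise to $\nu_i(w)$ and no other point of
$N_i$.  Thus $w$ is close to $m_i$ exactly when $i\le f(w)$, $i\ge g(w)$ or
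$i\in C_w$.  For $m_0$ and $m_D$ this agrees with the given relation.

\begin{proposition}[extension criterion]\label{prop:criterion}
Given a filling of all lines of $\Gamma$, define closeness as above and
declare any two new points close.  Then $\Gamma'$ is a partial $2d$-gon.
\end{proposition}

\begin{proof}
A new cycle has length at least $D+\rho(y,z)\ge2d$.  The only pair of old
points whose distance drops to $D$ or less is $(y,z)$.  If an old point
$w$ is within distance $D$ of a new point of $N_i$, the shortest path runs
through $y$ or $z$, and the definitions of $f$ and $g$ make the two points
close.  This gives (P1) and (P2).

Condition (P3) is inherited for an old point and an old line, and it is
vacuous for a new point and a new line.  If an old point $w$ has distance
at least $D$ from $N_i$, then $f(w)<i\le g(w)$, and $\nu_i(w)$ is the only
point of $N_i$ close to~$w$.

Finally, let a new point $u$ have distance at least $D$ from an old line
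$M$.  If $u=m_i$, then $p\le i\le q$, and the required point is the one
whose column contains~$i$.  If $u\in X_i$, then $p\le i\le q+1$.  For
$p<i\le q$ the required point is $\nu_i^{-1}(u)$.  For $i=p$ it is $y_M$,
because every other $w\in M$ has $f(w)=i-1$ and $\nu_i(w)=m_{i-1}$.  The
case $i=q+1$ follows by reflection.
\end{proof}

\section{Lines with at least four points}\label{sec:large}

Assume $s\ge3$.  Every point has a profile.  By
Proposition~\ref{prop:criterion}, Theorem~\ref{thm:extension}(a) follows
by applying the next statement to the initial path and then to the ears
of $\Gamma$ in the order of their construction.

\begin{proposition}\label{prop:large}
Any two profiles at the ends of a path of length $\ell\in\{D,d+1\}$ extend
to a filling of its lines.
\end{proposition}

\begin{proof}
Call a line of the path \emph{flat} if $y_M$ and $z_M$ are both side
points, and \emph{short} if moreover its width lies in $[2,10]$.  At a
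short line one of the distances from $y$ and $z$ is at most $(D+12)/2$.
That distance increases strictly for ten steps in both directions, so none
of the ten preceding or following lines is flat.

We first choose the columns $C_j$ at the vertices by marking \emph{sites}
$(j,i)$.  A site is \emph{eligible} if $0<j<\ell$ and
$f_j+2\le i\le g_j-2$.  Mark the two given columns and all sites $(j,f_j)$
and $(j,g_j)$.  Next, for each short line whose vertices have no marked
height in $[p,q]$, mark the height $p+1$ at one of its vertices.  Use
$e_1$ or $e_{\ell-1}$ for the first or last line, and otherwise a vertex
$e_j$ with $2\le j\le\ell-2$.  Finally, mark every eligible site with
$i+j$ even that is not horizontally or vertically adjacent to an earlier
mark.  The result is a column at each vertex.  The columns at the two
vertices of a line are disjoint on $[p,q]$.  They have two further
properties.

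\emph{(i) On a flat line of width at least $2$, one of the two columns
meets $[p,q]$.}  For short lines this was arranged.  For the others,
either a given column meets $[p,q]$, or one of the vertices has five
eligible sites with $i+j$ even that are not adjacent to a given column.
Marks for short lines exclude at most two of these.

\emph{(ii) For each $i\in[1,D]$ there is an inner vertex at which $\nu_i$
is undefined or is forced to be $m_{i-1}$ or $m_i$.}  Otherwise
$f_j\le i-2$ and $g_j\ge i+1$ at all inner vertices.  By
Lemma~\ref{lem:thin}, some $j\in[5,\ell-5]$ has $g_j-f_j>20$.  One of the
heights $i-1$, $i$ is then eligible at both $e_j$ and $e_{j+1}$, and no
short line has a vertex within two steps of~$e_j$.  So one of these sites
is marked, a contradiction.

For fixed $i$, the inner vertices at which a value $\nu_i\in X_i$ remains
to be chosen form intervals.  By (ii), each interval is adjacent to at most
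one end of the path.  Alternating two points of $X_i$ on it, we can make
$\nu_i$ differ at the two vertices of every line with $p<i\le q$.

Now fix a line $M$ of the path.  The heights in $[p,q]$ that belong to
neither vertex form intervals, which we distribute among the side points.
Consecutive heights must go to different points, $p$ must go to $y_M$, and
$q$ to~$z_M$.  By (i), no interval is constrained at both ends unless the
width is at most~$1$, and in that case the constraints are consistent.
Alternating two side points on each interval thus defines their columns.
For $p<i\le q$ the map $\nu_i$ is now defined, and is injective, on the two
vertices and on the points whose columns contain $i-1$ and~$i$.  Extend it
to a bijection $M\to N_i$.
\end{proof}

\section{Three points on a line: columns along a path}\label{sec:paths}

From now on $s=2$ and $d\ge10^7$.  A profile is determined by its column,
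and three columns on a line are compatible precisely when they partition
$[p,q]$.  All paths to be filled have length at most $d+1$, so by (P1)
their lines meet only at the vertices.

\subsection{Runs and steps}

Let $C$ be a column at $w\in M$.  Its \emph{runs} are the maximal intervals
in $[f(w),g(w)]\setminus C$.  To extend $C$ to a filling of $M$ is to
distribute each run alternately between the other two points of~$M$.  We
call this a \emph{step} from~$w$.  Each run has two distributions, and the
choices are independent, with two restrictions.  If $w\ne y_M$, the first
height of the lowest run must go to $y_M$.  If $w\ne z_M$, the last height
of the highest run must go to~$z_M$.  These runs are \emph{pinned}.  A step
always exists if $w\in\{y_M,z_M\}$ or if $C$ has at least two runs.

Put $c=2000$.  A line is \emph{wide} if its width exceeds $c$, and
\emph{narrow} otherwise.  A column is \emph{fine} if consecutive elements
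differ by at most $100$, and \emph{coarse} if they differ by at most
$1000$.  A column at a point $w$ of a wide line $M$ is \emph{passable} if
it has at least two runs, or $w=y_M$ and $f(w)\ge1$, or $w=z_M$ and
$g(w)\le D-1$.  Coarse columns are passable.

Along a path, the \emph{parity} of a site $(j,i)$ is that of $i+j$.  In a
step from $e_j$ to a neighbor $e_k$, a run has \emph{phase} $\eps$ if its
heights $i$ with $i+k\equiv\eps\pmod2$ go to~$e_k$.  Put
\[
 \Theta_k=\{i: i-4k\equiv0\text{ or }1\pmod{13}\}.
\]
A check of residues gives
\begin{equation}\label{eq:separated}
 i\in\Theta_k\ \Longrightarrow\
 i-1,\,i,\,i+1\notin\Theta_{k\pm1}\cup\Theta_{k\pm2}.
\end{equation}
In a \emph{standard step} to $e_k$, pinned runs receive their forced phase,
and some further runs may receive prescribed phases.  Of the remaining
runs, those of the form $\{i\}$ with $i\in\Theta_k$ receive phase~$1$, and
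all others phase~$0$.

\begin{lemma}[standard steps]\label{lem:standard}
Suppose that any $70$ consecutive heights contain at most three one-element
runs that are pinned or prescribed.  Then both columns produced by a
standard step are fine.
\end{lemma}

\begin{proof}
Any $70$ consecutive heights in $[p,q]$ contain $16$ consecutive heights
that avoid these runs.  If two consecutive ones among the $16$ are outside
$C$, they go to different points.  Otherwise $C$ alternates there.  The
$14$ inner heights then contain one-element runs of the same parity, some
in $\Theta_k$ and some not, and again both points receive a height.
\end{proof}

The next lemma will make $\Gamma'$ dense along the old ears.

\begin{lemma}[stirring]\label{lem:stirring}
A coarse column at the first vertex of a path of $1201$ wide lines extends
to a filling, with all other columns fine, in which every new point of
$\Gamma'$ is close to some vertex of the path.
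\end{lemma}

\begin{proof}
One standard step produces a fine column.  Write $X_i=\{n_i\}$, and divide
the new points $m_i$ and $n_i$ into $400$ classes according to their type
and to $i$ modulo $200$.  We spend three standard steps on each class.

Let $u\in\{m_i,n_i\}$ belong to the current class, and number the four
vertices involved from $0$ to~$3$.  We may assume $f_j<i\le g_j$ for these
vertices, since otherwise $u$ is close to one of them.  The lines are wide,
so after a reflection we may assume that $i$ is more than $500$ below
all~$g_j$.  Put $\nu^j=\nu_i(e_j)$.  Exactly one run of $C_j$ meets
$\{i-1,i\}$, and it is not the highest run.  If it is not pinned, its two
phases make $\nu^{j+1}$ equal to either of the two points of $N_i$
different from~$\nu^j$.  In that case we prescribe the phase with
$\nu^{j+1}=u$, unless $\nu^j=u$ already.

If $\nu^0\ne m_{i-1}$, then $\nu^1\ne\nu^0$.  So either $u\in\{\nu^0,\nu^1\}$,
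or $\nu^j=m_{i-1}$ for some $j\le1$.  In the latter case the run in
question begins at height~$i$.  It is pinned only if $f_j=i-1$ and
$f_{j+1}\ge f_j$, hence only if $f_j=f_{j+1}=i-1\ge0$.  By
Lemma~\ref{lem:distance}(b) this cannot happen in two consecutive steps.
Thus $u$ occurs among $\nu^0,\dots,\nu^3$.

The columns are fine, so different members of a class concern different
runs, and Lemma~\ref{lem:standard} applies to every step.
\end{proof}

\subsection{Checkerboard columns}

In this subsection we use only that $f$ and $g$ are integer functions on
the points of the lines of a path, with $g-f\ge100$, and that on each line
$f$ has a unique maximum and $g$ a unique minimum, differing by one from
the other two values.  Columns at adjacent vertices are \emph{compatible}
if they occur in a filling of the line.  Equivalently, they are disjoint on
$[p,q]$, and no two consecutive heights in $[p,q]$ are missing from both.

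For $\eps\in\mathbb Z/2$ define
\[
 K_j^\eps=\{f_j,g_j\}\cup\{i\in[f_j+2,\,g_j-2]: i+j\equiv\eps\}.
\]
The \emph{$\eps$-successor} at $e_k$ of a column $C$ at a neighbor $e_j$ is
obtained from $K_k^\eps$ by deleting the elements of
$C\cap[f_k+2,\,g_k-2]$.  Say that $\eps$ is \emph{obstructed at the bottom}
in this step if
\begin{equation}\label{eq:obstruction}
 f_k+1+k\equiv\eps\qquad\text{and}\qquad C\cap\{f_k+1,\,f_k+2\}=\varnothing,
\end{equation}
and define obstruction at the top by reflection.  There is no obstruction
at the bottom if $f_k=f_j-1$, because then $f_k+1\in C$.

If $\eps$ is unobstructed, the $\eps$-successor is compatible with~$C$.
Disjointness is clear.  Of two consecutive heights, one has parity $\eps$
at $e_k$, and it can be missing from both columns only if it equals $f_k+1$
or $g_k-1$.  The pair is then $\{f_k+1,f_k+2\}$ or its reflection.

\begin{lemma}[checkerboard columns]\label{lem:checkerboard}
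The following statements and their reflections hold.
\begin{enumerate}[label=(\alph*)]
\item The columns $K_j^\eps$ and $K_{j+1}^\eps$ are compatible.
\item Starting from any column at $e_0$, two $\eps$-successors lead to
$K_2^\eps$.  For at least one $\eps$, neither step is obstructed at the
bottom.  If $f_1=f_2=f_0-1$, this holds for both~$\eps$.
\item Suppose $g_{j-1}=g_{j+1}=g_j+1$, and suppose that $f=f_j+1$ at some
neighbor of~$e_j$.  For $\eps\ne\eps'$, some column at $e_j$ is compatible
with both $K_{j-1}^\eps$ and $K_{j+1}^{\eps'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $\eps$-successor of $K_j^\eps$ at $e_k$ is $K_k^\eps$.  If
$f_k\ge f_j$ and $f_k+1+k\equiv\eps$, then $f_k+2\in K_j^\eps$, so there is
no obstruction.

(b) The first successor $C_1$ is contained in $K_1^\eps$, which gives the
first assertion.  If $f_1+2\in C_1$, the second step is unobstructed at the
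bottom.  Now if the first step obstructs a parity, then $f_1+2\notin C_0$,
and the other parity puts $f_1+2$ into~$C_1$.  If it obstructs neither,
take $\eps\not\equiv f_2+3$.  In the last case of (b), the first step is
unobstructed and only $\eps\equiv f_1+3$ could be obstructed in the second.
For this parity $C_1$ contains $f_1+2=f_0+1$.

(c) Let $e_k$ be the neighbor whose given parity is $j+f_j+1$.  If
$f_k=f_j+1$, take $\{f_j,f_j+2,g_j\}$.  Otherwise the other neighbor has
$f=f_j+1$, and we take $\{f_j,g_j\}$.  In both cases the two given columns
are the successors of the chosen one, and \eqref{eq:obstruction} shows that
neither is obstructed.
\end{proof}

\subsection{Joining two columns}

We return to the functions $f$ and $g$ of~$\Gamma$.  If two points opposite
$y$ lie on a wide line, the third point receives the height~$0$, so exactly
one of the two receives the height~$1$.  Hence
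\begin{equation}\label{eq:parity}
 \text{along a path of points opposite $y$, the statement $1\in C_j$
 alternates.}
\end{equation}
The same holds for $z$ and the height $D-1$.  Columns at the two ends of a
path \emph{respect parity} if they are consistent with \eqref{eq:parity}
whenever all vertices are opposite $y$, and with its reflection whenever
all vertices are opposite~$z$.  By Lemma~\ref{lem:distance}(b), $f$ can be
constant on three consecutive vertices only with the value~$-1$.

\begin{lemma}[joining over a bounded distance]\label{lem:join}
Consider a path of $\ell$ wide lines, where $200\le\ell\le400$.  Suppose
that each of $f_j$ and $g_j$ is either constant on $[0,\ell]$ or
nonconstant on $[50,\ell-50]$.  Then passable end columns that respect
parity extend to a filling in which all other columns are coarse.
\end{lemma}

\begin{proof}
Put $F=\max f_j$ and $G=\min g_j$, so that $G-F>1200$.  Define
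\[
 S_j=\{i: i+j\text{ even},\ i\notin\Theta_j\}.
\]
By \eqref{eq:separated}, no two consecutive heights are missing from both
$S_j$ and $S_{j+1}$.

Take $40$ standard steps from $e_0$, prescribing nothing.  We claim that
$C_k$ agrees with $S_k$ on $[F+150,\,G-150]$ for $4\le k\le40$.  From $C_1$
on the columns are fine, so pinned runs stay away from these heights.  For
$k\ge2$, an odd site of $C_k$ can only come from a run $\{i\}$ with
$i\in\Theta_k$.  For $k\ge3$ this would make $i\pm1$ odd sites of
$C_{k-1}$, hence elements of $\Theta_{k-1}$, contrary to
\eqref{eq:separated}.  So for $k\ge3$ the column $C_k$ has only even sites,
and it has all even sites outside $\Theta_{k-1}\cup\Theta_k$.  For $k\ge4$,
an even site in $\Theta_k$ is therefore a one-element run of $C_{k-1}$ and
is omitted, while all other even sites are taken.  This proves the claim.
The same holds for $40$ standard steps from~$e_\ell$.

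If $f$ is nonconstant, choose $j^*\in[50,\ell-50]$ such that $f=f_{j^*}+1$
at a neighbor of $e_{j^*}$.  Choose $h\in[F+200,\,F+210]$, with
$h\in S_{j^*}$ if $j^*$ is defined.  Choose $h'$ near $G-200$ in the
reflected way.  On the heights $[h,h']$ we use $S_j$ for
$4\le j\le\ell-4$, and the standard steps for the remaining~$j$.

It remains to fill the heights below $h$ and above $h'$.  Compatibility
involves only pairs of consecutive heights, so these two problems are
independent, and we treat the first.  Between $e_4$ and $e_{\ell-4}$,
replace $g$ by the function $g'$ that equals $h$ at the points receiving
the height $h$, and $h+1$ at the others.  We need a filling for $(f,g')$.

Among any $26$ consecutive indices there is a $j$ with $h+j$ even and
$h\in\Theta_j$.  Then $h\in S_{j\pm2}$ by \eqref{eq:separated}.  So there
is $j_1\in[4,30]$ such that $g'$ takes the values $h,h+1,h+1$ at
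$e_{j_1},e_{j_1+1},e_{j_1+2}$.  Keep the standard steps up to $e_{j_1}$.
By Lemma~\ref{lem:checkerboard}(b), two more steps lead to
$K_{j_1+2}^\eps$ for some $\eps$: one parity is unobstructed at the bottom,
and both are unobstructed at the top.  From the other end we reach
$K_{j_2-2}^{\eps'}$ for some $j_2\ge\ell-30$ in the same way.

If $\eps=\eps'$, Lemma~\ref{lem:checkerboard}(a) completes the filling.
This is the case if $f$ is constant, because the end columns respect
parity.  If $\eps\ne\eps'$, apply Lemma~\ref{lem:checkerboard}(c) at
$e_{j^*}$ and part (a) elsewhere.

Below $h$ and above $h'$ each column occupies fewer than $650$ heights.  In
between, the columns at vertices and at side points have gaps of at most
$100$.  So all columns other than the given ones are coarse.
\end{proof}

\begin{corollary}[joining]\label{cor:join}
On a path of at least $400$ wide lines, passable end columns that respect
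parity extend to a filling in which all other columns are coarse.

More precisely, there are a subpath $J$ of length at most $400$ and at most
four lines outside $J$, on which the phase of the lowest or highest run is
prescribed, with the following property.  Any steps from the two ends of
the path to the ends of $J$ that obey these prescriptions and produce
coarse columns can be completed in this way.
\end{corollary}

\begin{proof}
Fix $j_0$ at distance at least $200$ from both ends, and put
$J_k=[j_0-50k,\,j_0+50k]$.  Each of $f$ and $g$ is constant on $J_{k-1}$
and nonconstant on $J_k$ for at most one~$k$.  So $J=J_k$ satisfies the
hypothesis of Lemma~\ref{lem:join} for some $k\in\{2,3,4\}$.

Suppose that $f$ is constant on $J$, and let $I\supseteq J$ be the maximal
interval on which $f=-1$.  Fix an alternation of the statement $1\in C_j$
on $I$ that agrees with the given column at each end of the path contained
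in~$I$.  A step that enters $I$ starts from a vertex with $f=0$ which is
$y$-nearest on its line.  The lowest run contains the height~$1$, and we
prescribe its phase to fit the alternation.  Treat $g$ likewise.
Passability ensures that no run receives two conditions.  Standard steps
meet all requirements, the resulting columns at the ends of $J$ respect
parity, and Lemma~\ref{lem:join} applies.
\end{proof}

\section{The core and the admissible columns}\label{sec:core}

Assume now that $\Gamma$ is dense.  The \emph{core} $T$ is the set of
points on narrow lines.  It contains $y$ and $z$, and its points satisfy
$g-f\le c+2$.  Columns in the core need not have two runs, so we cannot
step into the core freely.  We fill it first and then record the conditions
that this imposes elsewhere.

\subsection{Filling the narrow lines}

\begin{lemma}[separation]\label{lem:separation}
\leavevmode
\begin{enumerate}[label=(\alph*)]
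\item The $y$-line and the $z$-line of a core point are narrow, when they
exist.
\item Every column at a core point is passable on every wide line through
that point.
\item A path of wide lines between two distinct core points has length
greater than $D/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ lie on a narrow line $M$, and let $M'\ne M$ be its $y$-line.  Then
$p(M')=p(M)+1$ and $q(M')\le g(w)\le q(M)+1$, which gives (a).

After a reflection, a core point $w$ has $\delta(y,w)\le(D+c+2)/2$.  By
(a), it is $y$-nearest on every wide line through it, which gives (b).
Along a path of at most $D/3$ wide lines starting at $w$, the distance from
$y$ therefore increases at each step and stays below~$D$.  The last line is
the $y$-line of the last vertex, so that vertex is not in $T$ by (a).
\end{proof}

\begin{proposition}[the core filling]\label{prop:core}
The narrow lines have a filling.
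\end{proposition}

\begin{proof}
Write $a(M)=D-p(M)$, and put $h=\lfloor D/2\rfloor$.  Call a narrow line
\emph{oblique} if $y_M\ne z_M$.  Let $M$ be oblique with
$h\le a(M)\le h+c+3$.  The $z$-line of $z_M$ is oblique of the same width,
with $a$ increased by one.  The $y$-line of $y_M$ is oblique of the same
width, with $a$ decreased by one.  Hence the oblique lines in this range
form paths of length $c+4$, which we call \emph{bridges}.  A bridge is
oriented so that $f$ and $g$ both decrease by one at each step.  Every
point of an oblique line has that line as its $y$-line or its $z$-line, so
distinct bridges are disjoint.

Any two columns at the ends of a bridge extend to a filling of it.  To see
this, let $b=g_j-f_j\le c+1$.  In a forward step only the highest run is
pinned, and its phase is $g_0$.  Giving all runs this phase twice leads to
the column consisting of $f_2$ and of all heights $g_2,g_2-2,\dots$ that
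are at least $f_2+2$.  Two backward steps from the other end lead to the
reflected column.  If $b$ is even, both are of the form
$\{f_j,f_j+2,\dots,g_j\}$, and consecutive columns of this form are
compatible.  If $b$ is odd, they are $W(0)$ and $W((b-3)/2)$, where
\[
 W(k)=\{f_j,f_j+2,\dots,f_j+2k\}\cup\{f_j+2k+3,\,f_j+2k+5,\dots,g_j\}.
\]
Give all one-element runs of $W(k)$ to the next vertex.  The two phases of
the remaining run lead to $W(k)$ and to $W(k+1)$, the latter being allowed
when $k<(b-3)/2$.  The $c$ remaining steps therefore suffice.

Start with the columns $\{D\}$ at $y$ and $\{0\}$ at~$z$.  Fill the narrow
lines with $a(M)<h$ in order of increasing $a(M)$, by a step from~$y_M$.
The other two points have $M$ as their $y$-line and have not been treated
before.  By Lemma~\ref{lem:separation}(a), this reaches exactly the core
points with $\delta(y,\cdot)\le h$.

Fill the remaining narrow lines in order of increasing $q(M)$, by a step
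from $z_M$, except that a bridge is filled all at once when its last line
comes up.  The point $z_M$ has a column by then, since it is $z$ or its
$z$-line has been treated.  If $M$ is not in a bridge, its other two points
have $\delta(y,\cdot)>h$ and have $M$ as their $z$-line, so they have no
columns yet.  In a bridge, the first vertex has $\delta(y,\cdot)=h$.  The
points other than the two ends have $\delta(y,\cdot)>h$ and have their
$z$-lines in the bridge.  So exactly the two ends have columns when the
bridge is filled.
\end{proof}

We fix this filling of the narrow lines.

\subsection{The two forests}

Put $K=400$ and $r=3000$.  By (P1) and Lemma~\ref{lem:separation}(c), two
different paths of wide lines from core points to the same point have total
length greater than $D/3$.  In particular, each point within distance $K+1$
of $T$ has a unique shortest path from~$T$.  A wide line at distance at
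most $K$ from $T$ has a unique point nearest to $T$, and the shortest paths
to its other two points end with that line.

Let $Z$ be the graph on the points opposite $z$ in which two points are
adjacent if they lie on a wide line.  A point is \emph{$z$-tied} if its
component in $Z$ contains a core point.  Define \emph{$y$-tied} by
reflection.  A point is \emph{tied} if it is one or the other.

\begin{lemma}[ties]\label{lem:ties}
The following statements and their reflections hold.
\begin{enumerate}[label=(\alph*)]
\item The graph $Z$ is a forest, and each component contains at most one
core point.
\item If a $z$-tied point $w$ is within distance $K+1$ of $T$, its path in
$Z$ from the core is the shortest path from $T$ to~$w$.
\item Let $v$ and $v'$ be $z$-tied vertices of an ear, at most $D/4$ apart
along it.  If no vertex between them is within distance $r$ of $y$, then
all vertices between them are opposite~$z$.
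\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the set of points within distance $r$ of~$y$, and let $I$ be a
set of at most $D/4+1$ consecutive vertices of one ear.  We claim that
there is no cycle each of whose vertices is in $B$, in $I$, or
opposite~$z$.  By \eqref{eq:cycle}, such a cycle would contain a whole ear.
By (P1), the vertices of that ear in $B$ lie in an interval of $2r+1$
vertices.  Those in $I$ form an interval or number at most two.  This
leaves $R$ consecutive vertices opposite $z$, contrary to density.

Hence $Z$ is a forest.  Also, a path in $Z$ between two points of $B$
coincides with the path between them in the tree of geodesics from $y$, so
it has length at most~$2r$.  By \eqref{eq:gap}, a point opposite $z$ and
within distance $K+1$ of $T$ has distance at most $c+2K+3\le r$ from~$y$.
Now (a) and (b) follow from Lemma~\ref{lem:separation}(c) and the
uniqueness of short paths from the core.

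In (c), the points $v$ and $v'$ are joined by a walk through $y$ whose
vertices are in $B$ or opposite~$z$.  If a vertex between $v$ and $v'$ were
close to $z$, this walk would avoid it.  Together with the segment of the
ear, the walk would then contain a cycle of the excluded kind.
\end{proof}

\subsection{Admissible columns}

\begin{definition}\label{def:admissible}
At a core point, only the fixed column is \emph{admissible}.  At any other
point $w$, a column $C$ is \emph{admissible} if it has the following
properties.
\begin{enumerate}[label=(A\arabic*)]
\item It is coarse.
\item If $w$ is $z$-tied, the statement $D-1\in C$ has the value obtained
by alternation along the path in $Z$ from the core.  The reflected
condition holds if $w$ is $y$-tied.
\item If $\rho(T,w)\le K$, then $C$ occurs in a filling of the shortest
path from $T$ to $w$ that has the fixed column at the core point and coarse
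columns at all other points.
\end{enumerate}
\end{definition}

\begin{proposition}[admissible steps]\label{prop:admissible}
An admissible column at a point $w$ of a line $M$ extends to a filling of
$M$ by admissible columns.

Suppose that $M$ has distance greater than $K$ from $T$, that it contains
no $z$-tied point unless $w$ is opposite $z$, and that it contains no
$y$-tied point unless $w$ is opposite~$y$.  Then every extension by coarse
columns is admissible.
\end{proposition}

\begin{proof}
On a narrow line use the fixed filling.  Let $M$ be wide, and suppose first
that its distance $k$ from $T$ is at most~$K$.  Consider the shortest path
from $T$ to $M$, continued along~$M$.  It suffices to find a filling of
this path with the fixed column at the core point, the given column at $w$,
and coarse columns outside the core.  Indeed, the three columns on $M$ then
satisfy (A1) and (A3), and they satisfy (A2) by Lemma~\ref{lem:ties}(b) and
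\eqref{eq:parity}.

If $w$ is the point of $M$ nearest to $T$, append a standard step to the
filling given by (A3), or start with this step if $w\in T$.  If $w$ is not
nearest and $k<K$, condition (A3) at $w$ is the required statement.  If $w$
is not nearest and $k=K$, the path from $T$ to $w$ has length $401$.  Its
end columns are passable, and they respect parity by (A2).  So
Corollary~\ref{cor:join} applies.

Now suppose that $M$ has distance greater than $K$ from $T$, so that only
(A1) and (A2) are needed.  The number of points of $M$ opposite $z$ is zero
or two, and in the latter case they are adjacent in~$Z$.  If $w$ is one of
them, the condition (A2) for $z$ passes automatically to the other.  If $w$
is not one of them and they are tied, then $w=z_M$ and $g(w)=D$.  The
highest run at $w$ is then unpinned and contains $D-1$, and one of its two
phases satisfies (A2) at both points.  The same applies to $y$ and the
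lowest run, which is a different run because the column is coarse.  A
standard step with these prescriptions proves the first assertion.  Under
the hypotheses of the second, no prescription is needed.
\end{proof}

\section{Completion of the construction}\label{sec:completion}

\subsection{Filling an old ear}

We keep the assumptions of Section~\ref{sec:core}.

\begin{proposition}[ears]\label{prop:ear}
Admissible columns at the two ends of an ear $E$ of $\Gamma$ extend to a
filling of $E$ by admissible columns such that, for every new point $u$ of
$\Gamma'$, any $R$ consecutive vertices of $E$ include one close to~$u$.
\end{proposition}

\begin{proof}
Call a line of $E$ \emph{exceptional} if
\begin{enumerate}[label=(E\arabic*)]
\item it is wide and has a vertex within distance $K+1$ of $T$; or
\item it has a vertex within distance $r$ of $y$ or of $z$; or
\item one of its vertices is $z$-tied and the other is close to $z$, or the
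reflected statement holds.
\end{enumerate}
Consider a segment of at most $D/4$ lines of~$E$.  By
Lemma~\ref{lem:separation}(c), it contains at most two maximal stretches of
wide lines.  Within one stretch, any two vertices within distance $K+1$ of
$T$ are at most $2K+2$ apart, again by Lemma~\ref{lem:separation}(c) and
(P1).  So the lines of type (E1) are covered by two intervals of at most
$2K+4$ lines.  Those of type (E2) are covered by two intervals of at most
$2r+2$ lines.  Outside the latter, Lemma~\ref{lem:ties}(c) and density show
that the tied vertices lie in at most four intervals of fewer than $R$
vertices, and that there are at most eight lines of type (E3).

We fill $E$ by stepping inward from both ends.  If $E$ has a vertex in the
core, we let the two sides meet there; they agree because only one column
is admissible at that vertex.  Otherwise all lines of $E$ are wide.  Since
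$D/4>20R$, the description above gives a stretch of $R$ consecutive lines
that are not exceptional and have no tied vertex.  These lines have no tied
side point either, so all coarse columns at their points are admissible.
By density, the vertices of the stretch are neither all opposite $y$ nor
all opposite~$z$.  Hence any end columns respect parity.  We let the two
sides meet in the subpath $J$ that Corollary~\ref{cor:join} provides for
this stretch.  The lines of $J$, and the at most four lines with
prescriptions, are from now on also counted as exceptional.

On those four lines use standard steps with the required prescriptions.  On
the other exceptional lines outside $J$, and on narrow lines, use
Proposition~\ref{prop:admissible}.  Divide each maximal interval of
unexceptional wide lines into consecutive blocks of $1201$ lines and a
shorter remainder.  Use Lemma~\ref{lem:stirring} on the blocks and standard
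steps on the remainder.  These steps are admissible by the second assertion
of Proposition~\ref{prop:admissible}.  Finally fill $J$, if it is present,
by Corollary~\ref{cor:join}.

In a segment with $R$ vertices, the exceptional lines are covered by $17$
intervals of total length less than $15\,000$.  The segment therefore
contains $4700$ consecutive unexceptional lines.  They are all wide or all
narrow, because a wide line next to a narrow one is of type (E1).  If they
are wide, they contain a complete block, and Lemma~\ref{lem:stirring} gives
a vertex close to~$u$.  If they are narrow, let $u\in N_i$.
Lemma~\ref{lem:thin} with $k=c+2$ gives a vertex with $i\le f$ or $i>g$,
and this vertex is close to all points of~$N_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}(b)]
Since $\Gamma$ is connected, Proposition~\ref{prop:admissible} shows that
every point has an admissible column.  Choose one at an end of the initial
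path, and fill that path by admissible steps.  Then fill the ears in the
order of their construction by Proposition~\ref{prop:ear}.  At each stage
the only points that already have columns are the two ends of the ear and
the core points, and the latter always receive their fixed columns.  We
obtain a filling of all lines, so $\Gamma'$ is a partial $2d$-gon by
Proposition~\ref{prop:criterion}.

Density holds for old points and old ears by assumption, and for new points
and old ears by Proposition~\ref{prop:ear}.  A new point is close to all
vertices of the new ear.  The column at an old point is coarse or spans at
most $c+3$ heights, so among any $c+3<R$ consecutive vertices of the new
ear one is close to that point.
\end{proof}

\subsection{The limit polygon}\label{sec:consequences}

\begin{proof}[Proof of Theorems~\ref{thm:three} and~\ref{thm:orders}]
Let $n=2d$ satisfy the stated bound.  Start with a cycle of length $2d$,
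regarded as a path of length $d+1$ with one ear.  Choose a bijection between
the side points of each pair of opposite lines of the cycle.  Declare two
points close if their distance is at most $D$ or if they correspond under
one of these bijections.  This is a partial $2d$-gon.  It is dense, since
each point is close to all but at most two vertices of the cycle.

Apply Theorem~\ref{thm:extension} repeatedly, treating pending pairs in the
order in which they arise.  Each stage has finitely many, so every pending
pair is eventually joined by an ear.  The union $\Delta$ of the stages has
$s+1$ points on each line and no cycle of length less than $2d$.  By (P3),
every point of $\Delta$ has distance at most $D$ from every line.  So the
incidence graph has diameter at most $2d$ and girth at least $4d$.  The
initial cycle shows that both bounds are attained, and $\Delta$ is a
generalized $n$-gon.

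Opposite points of $\Delta$ lie on equally many lines.  Any two collinear
points have a common opposite point, because lines have at least three
points.  Thus $\Delta$ has an order $(s,t)$.  If $t$ were finite, $\Delta$
would be finite, contrary to the Feit--Higman theorem.  Hence
$t=\aleph_0$, which proves Theorem~\ref{thm:three}.

Being a generalized $n$-gon with $s+1$ points on each line is a first-order
property.  By the L\"owenheim--Skolem theorem, $\Delta$ has an elementary
extension of any infinite cardinality $\kappa$, and this has order
$(s,\kappa)$.  Conversely, the Feit--Higman theorem excludes finite $t$,
and for odd $n$ one has $s=t$ \cite[\S1.5]{VM}.  This proves
Theorem~\ref{thm:orders}.
\end{proof}

\subsection{Euclidean realizations}

We return to the kernel from which we started.

\begin{proposition}\label{prop:euclidean}
If the kernel \eqref{eq:kernel} is positive semidefinite on a generalized
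$2d$-gon of order $(2,t)$, then $t+1\le4^d/3$.  In particular, for
$d\ge10^7$ its positivity is not a consequence of the polygon axioms.
\end{proposition}

\begin{proof}
Realize the kernel by unit vectors $v_u$ in a Hilbert space, and choose
opposite points $x$ and~$x'$.  For each line $L=\{x,u,u'\}$ through $x$ put
$w_L=v_u-v_{u'}$.  These vectors are pairwise orthogonal and have squared
length~$3$.  One of $u$, $u'$ has distance $d-1$ from $x'$ and the other
has distance $d$, so $\langle v_{x'},w_L\rangle=\pm3\cdot2^{-d}$.  Bessel's
inequality gives $3(t+1)4^{-d}\le1$.  The last assertion follows from
Theorem~\ref{thm:three}.
\end{proof}

\begin{remark}[scope of the construction]\label{rem:scope}
We have not tried to optimize the constants.  The method does need room for
a joining stretch and for the stirring blocks on every ear, and it gives no
information about hexagons or octagons with three points on a line.  Some
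lower bound on $n$ is necessary, by Cameron's theorem on quadrangles.
\end{remark}

\begin{problem}[the smallest gonality]\label{prob:smallest}
What is the least $n$ for which an infinite generalized $n$-gon with three
points on each line exists?  Do such polygons exist for all larger even~$n$?
\end{problem}

\end{document}
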